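# Stable quasipatterns of arbitrarily high order in a model of two-frequency forced waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Lifshitz–Petrich equation, the standard model of parametric waves with two critical wavenumbers. We show that a single wavenumber ratio, 2cos(π/12), supports stable quasipatterns of arbitrarily high order. These states are superpositions of any number of rotated 12-fold patterns. They are exact steady solutions, linearly stable against every square-integrable disturbance of the plane. Equally spaced orientations give 24-, 36-, 48-, 72-fold, … symmetry, and almost every other choice of orientations also gives a stable state. Adding an arbitrarily weak higher-order term gives exact 12M-fold symmetry for every M. The proof combines an arithmetic bound on 3- and 4-wave resonances with a Newton iteration that controls the small divisors.

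## I. Background

Resonances between two length scales can lock many waves into one pattern. It is natural to expect each rotational symmetry to require its own ratio of scales. Our purpose is to show that one ratio supports stable states of unbounded rotational order.

This section fixes the notation and reviews earlier work. Section II describes the model, and Sec. III states the theorem and explains its mechanism. Section IV analyzes the resonant interactions. Section V constructs the exact solutions and proves their stability.

### A. Notation

Wavevectors are identified with complex numbers, and $\mathbb U_n$ is the group of $n$th roots of unity. We set
$$\zeta=e^{i\pi/6},\qquad q=|1+\zeta|=2\cos(\pi/12),\qquad q^2=2+\sqrt3 .$$
The critical set $\Sigma$ is the union of the circles $|k|=1$ and $|k|=q$. The usual 12-fold pattern has the 24 wavevectors
$$S=\mathbb U_{12}\cup(1+\zeta)\mathbb U_{12}\subset\Sigma .$$
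A *copy* of $S$ is a set $\gamma S$ with $|\gamma|=1$. Given $M$ copies $\gamma_jS$, we write $P$ for their union and $\Gamma$ for the additive group generated by $P$. For $k\in\Gamma$, $\|k\|$ is the least number of vectors of $P$ that sum to $k$. Hats denote Fourier coefficients.

### B. Experiments with two forcing frequencies

Edwards and Fauve [1] found 12-fold quasipatterns in two-frequency Faraday waves. Arbell and Fineberg [2] mapped out the resonant states of this system. Among these are superpositions of two rotated hexagonal patterns, and "unlocked" states whose spectra fill two circles. They also obtained 10-fold and approximately 8-fold quasipatterns by tuning the angle of a resonant triad. They proposed that retuning this angle would give $2n$-fold patterns for any $n$.

### C. Model equations and nonlinear analysis

The tuning mechanism is due to Müller [3] and to Frisch and Sonnino [4]. Amplitude equations can favor any order if their angular coupling function is chosen for the purpose [3,5]. Rucklidge and Silber [6] designed forcing functions that gave approximate 14- and 20-fold patterns numerically. Echebarria and Riecke [7] studied sideband instabilities of quasipatterns within amplitude equations.

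Lifshitz and Petrich [8] introduced a model with two critical circles and no adjustable angular coupling, and found a 12-fold state. They suggested that 18- or 24-fold order might be reached with three or four frequencies, and left the stability of higher orders open.

Savitz, Babadi and Lifshitz [9] compared the energies of candidate states in the limit of perfect wavenumber selection. In the original model, the only quasipatterns of lowest energy were 10- and 12-fold. They reached 8- and 18-fold order with four length scales, and $6n$-fold order by replacing the quartic energy with a specially designed function. Their metastability tests cover a finite list of perturbations.

Exact quasipatterns pose a small divisor problem [10]. Braaksma, Iooss and Stolovitch [11] proved their existence for the Swift–Hohenberg equation. Iooss and Rucklidge [12] treated two hexagonal patterns superposed at almost any angle, which is the construction closest to ours. Melbourne et al. [13] constructed time-dependent quasipatterns in general Euclidean-invariant systems. These existence results do not establish stability on the plane.

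## II. Model system

We consider
$$\partial_tu=-c(\nabla^2+1)^2(\nabla^2+q^2)^2u-f(u),\qquad f(u)=-\varepsilon u-\alpha u^2+u^3-\eta u^{N-1},\tag{1}$$
on $\mathbb R^2$. For $\eta=0$ this is the Lifshitz–Petrich equation. The last term is used only in part (c) of the theorem. The model allows all triads among the two circles, whereas in a fluid the temporal parity of the waves can forbid some of them [2].

The linearization about a steady state $u$ is $\partial_tw=-\mathcal Hw$, where
$$\mathcal H=c(\nabla^2+1)^2(\nabla^2+q^2)^2+f'(u).$$
We call $u$ *stable* if the quadratic form $\langle w,\mathcal Hw\rangle$ is positive for every nonzero $w\in H^4(\mathbb R^2)$. By the spectral theorem, the $L^2$ norm of every solution of the linearized equation then decreases to zero. No symmetry or lattice is imposed on $w$.

## III. Overview of the stable states

We call a state close to $\sum_{k\in P}e^{ik\cdot x}$ a *multiple dodecagonal state* (MDS).

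**Theorem.** *Let $M\ge1$ and $N=12M$, and suppose that*
$$\frac{123}{8}<\alpha<\frac{69}{4},\qquad \varepsilon=72M+69-8\alpha. \tag{2}$$
*Assume one of the following.*

*(a) $\eta=0$, $\gamma_j=e^{2\pi ij/N}$, and $M$ has no prime factors other than 2 and 3.*

*(b) $\eta=0$, and $(\gamma_1,\dots,\gamma_M)$ lies outside a set of measure zero that depends only on $M$.*

*(c) $\eta>0$ is sufficiently small, depending on $M$ and $\alpha$, and $\gamma_j=e^{2\pi ij/N}$.*

*Then, for every sufficiently large $c$, Eq. (1) has a stable, real analytic steady solution $u=\sum_{k\in\Gamma}\hat u(k)e^{ik\cdot x}$ with*
$$\sum_{k\in\Gamma}|\hat u(k)-\mathbf 1_P(k)|=O(\eta)+O(c^{-1/2}).$$
*In cases (a) and (c), $u$ is invariant under rotation by $2\pi/N$. The threshold for $c$ and the constant in $O(c^{-1/2})$ depend on $M,\alpha,\eta$ and the $\gamma_j$.*

For $\eta=0$, large $c$ means proximity to onset. Rescaling $u$ and $t$ replaces $(c,\varepsilon,\alpha)$ by $(1,\varepsilon/c,\alpha/\sqrt c)$ and preserves $\varepsilon^*=\varepsilon/\alpha^2$. The theorem therefore applies near onset along each parabola $\varepsilon=\varepsilon^*\alpha^2$ with
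$$\frac{16(72M-69)}{69^2}<\varepsilon^*<\frac{64(72M-54)}{123^2}.$$

| $M$ | Symmetry in case (a) | Stable at least for |
|---|---|---|
| 2 | 24-fold | $0.253\le\varepsilon^*\le0.380$ |
| 3 | 36-fold | $0.495\le\varepsilon^*\le0.685$ |
| 4 | 48-fold | $0.736\le\varepsilon^*\le0.989$ |

Consecutive windows overlap from $M=4$ onward. Thus (b) supplies stable states for every $\varepsilon^*\ge0.736$.

The mechanism can be seen by giving copy $j$ a single amplitude $A_j$. The resonance counts of Sec. IV give, for $\eta=0$ and $c\to\infty$,
$$\dot A_j=-mA_j+8\alpha A_j^2-69A_j^3,\qquad m=72\sum_iA_i^2-\varepsilon .$$
Different copies interact only through the common damping $m$. The 3-wave resonances inside a copy sustain it against this damping, and its internal 4-wave resonances saturate it. Under (2), both $A_j=1$ and $A_j=0$ are stable at fixed $m=8\alpha-69$. Existing copies persist and new ones decay, whatever the value of $M$. The rest of the paper extends this observation to all perturbations and to finite $c$.

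## IV. Multiple dodecagonal states (MDS)

Let $u_0=\sum_{k\in P}a_ke^{ik\cdot x}$ with $a_k=a_{-k}>0$. Put $V=f'(u_0)$ and $m=\hat V(0)$. We will verify four conditions.

- **(C1)** The Fourier coefficients of $f(u_0)$ vanish on $\Sigma$. Also $\hat V(k-p)=0$ for $k\in P$ and $p\in\Sigma\setminus P$.
- **(C2)** The matrix $H_P=(\hat V(k-k'))_{k,k'\in P}$ is positive semidefinite. Its kernel consists exactly of the vectors $(a_kg(k))_{k\in P}$ with $g:\Gamma\to\mathbb C$ additive.
- **(C3)** For every $p\in\Sigma\setminus P$, $\ \sum_{p'\in\Sigma,\,p'\ne p}|\hat V(p-p')|<m$.
- **(C4)** There are $C$ and $\tau\ge1$ such that $|k|^{-1}\le C\|k\|^\tau$ for all nonzero $k\in\Gamma$.

Section V shows that these conditions yield a stable exact solution near $u_0$.

Until Sec. IV E we take $\eta=0$ and $a_k=1$. In Secs. IV A–C the $\gamma_j$ are any roots of unity that are distinct modulo $\mathbb U_{12}$.

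### A. Resonance conditions

Choose a multiple $n$ of 12 with all $\gamma_j\in\mathbb U_n$. Let $\mathbb K=\mathbb Q(\mathbb U_n)$, with ring of integers $\mathcal O=\mathbb Z[\mathbb U_n]$. We use the following standard facts [14].

- Every embedding $\sigma:\mathbb K\to\mathbb C$ commutes with complex conjugation.
- An element of $\mathcal O$ of modulus 1 lies in $\mathbb U_n$ (Kronecker's theorem).
- For a root of unity $\omega\ne1$, the number $1-\omega$ is a unit unless $\omega$ has prime power order $\ell^j$. In that case $(1-\omega)^{\varphi(\ell^j)}$ is $\ell$ times a unit.

Since $1+\zeta$ is a unit, Kronecker's theorem gives
$$\mathcal O\cap\Sigma=\mathbb U_nS. \tag{3}$$

**Lemma 1.** *If at most four vectors of $\mathbb U_nS$ sum to zero, then those belonging to each copy sum to zero separately.*

*Proof.* We adapt Mann's argument [15]. It suffices to show that at most four elements of $\mathbb U_n$, distinct modulo $\mathbb U_{12}$, are linearly independent over $\mathbb Q(\zeta)$. This is trivial for $n=12$. Otherwise write $n=\ell n'$ with $\ell$ prime and $12\mid n'$.

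Let $\omega$ have order $n$ if $\ell\mid n'$, and order $\ell$ if $\ell\nmid n'$. Sorting a relation by the cosets $\omega^j\mathbb U_{n'}$ gives $\sum_{j=0}^{\ell-1}x_j\omega^j=0$ with $x_j\in\mathbb Q(\mathbb U_{n'})$. If $\ell\mid n'$, these powers of $\omega$ are independent over that field, so all $x_j$ vanish. If $\ell\nmid n'$, the $x_j$ are all equal. Since then $\ell\ge5$, one coset contains no term, so again all $x_j$ vanish. Induction on $n$ completes the proof. ∎

Together with (3), this gives the following property.

**(R)** The copies are disjoint. If three or four vectors sum to zero, one lying in $\Sigma$ and the others in $P$, then they lie in a single copy $\gamma_jS$ or form two opposite pairs.

Let $r(s)$ count the ordered pairs in $P$ with sum $s$. Then $r(0)=24M$. By (R), $r(k-k')=2$ and $k-k'\notin P$ when $k,k'$ lie in different copies. For $k\neq k'$ in the same copy, the pairs $(|k-k'|^2,\ r(k-k'))$ are as follows.

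| Angle | 30° | 60° | 90° | 120° | 150° | 180° |
|---|---|---|---|---|---|---|
| Both inner | $q^{-2}$, 2 | 1, 8 | 2, 6 | 3, 2 | $q^2$, 8 | 4, 1 |
| Both outer | 1, 8 | $q^2$, 8 | $2q^2$, 6 | $3q^2$, 2 | $q^4$, 2 | $4q^2$, 1 |

| Angle | 15° | 45° | 75° | 105° | 135° | 165° |
|---|---|---|---|---|---|---|
| One of each | 1, 8 | 2, 6 | $q^2$, 8 | $4+\sqrt3$, 2 | $2q^2$, 6 | $5+2\sqrt3$, 2 |

To check the counts, note that an entry of the first table represents 24 ordered pairs (12 at 180°), and an entry of the second represents 48. The ring $\mathbb Z[\zeta]$ has one prime over 2 and one over 3, while 13 splits completely. By Kronecker's theorem it has 12 vectors of each listed length, except for the squared lengths $4+\sqrt3$ and $5+2\sqrt3$, which have norm 13 and 24 vectors each. The symmetries of $S$ act transitively on each of these sets, so $r$ is the number of pairs divided by the number of vectors.

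At $k\in P$, the coefficient of $u_0^2$ is therefore 8. The coefficient of $u_0^3$ is
$$\sum_{k'\in P}r(k-k')=24M+(8\cdot8+6\cdot6+8\cdot2+1)+48(M-1)=72M+69.$$
Equation (2) and property (R) now give (C1). We also have
$$m=8\alpha-69>54,\qquad \hat V(s)=3r(s)-2\alpha\mathbf 1_P(s),\quad |\hat V(s)|\le18\quad(s\ne0). \tag{4}$$

### B. Amplitude and phase perturbations

Every entry of $H_P$ between different copies equals 6. Hence
$$H_P=G\oplus\dots\oplus G+6\,\mathbf 1\mathbf 1^{T},$$
where the $24\times24$ matrix $G$ does not depend on $M$. Put $b=2\alpha-18$. The diagonal entries of $G$ are $4b-3$. Its other entries are $-b,\,12,\,0,\,-3$ according as $r=8,\,6,\,2,\,1$.

On vectors proportional to $e^{il\arg k}$ on each circle, $G$ reduces to a symmetric $2\times2$ matrix. With $\psi=\pi l/6$, its entries are
$$\begin{aligned}
G_{11}&=4b-3-2b(\cos2\psi+\cos5\psi)+24\cos3\psi-3\cos6\psi,\\
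G_{22}&=4b-3-2b(\cos\psi+\cos2\psi)+24\cos3\psi-3\cos6\psi,\\
G_{12}&=-2b\big(\cos\tfrac\psi2+\cos\tfrac{5\psi}2\big)+24\big(\cos\tfrac{3\psi}2+\cos\tfrac{9\psi}2\big).
\end{aligned}$$

| $l$ | 0 | ±1, ±5 | ±2, 6 | ±3 | ±4 |
|---|---|---|---|---|---|
| Eigenvalues | $66-4b$, $4b-30$ | $0$, $6b$ | $4b-30$ (twice) | $6b$ (twice) | $4b-30$, $8b+66$ |

By (2), $51/4<b<33/2$. Thus $G$ is positive semidefinite, with a four-dimensional kernel orthogonal to $\mathbf 1$.

The null vectors are $(1,q)$ for $l=\pm1$ and $(1,1/q)$ for $l=\pm5$. They are the restrictions to $S$ of the four embeddings $\zeta\mapsto\zeta^l$, which span the additive maps on $\mathbb Z[\zeta]$. Consequently
$$H_P\ge0,\qquad \ker H_P=\{g:\ g \text{ is additive on each } \gamma_j\mathbb Z[\zeta]\text{ separately}\}. \tag{5}$$

This is (C2) whenever the $\gamma_j$ are linearly independent over $\mathbb Q(\zeta)$. They are independent in case (a), because $e^{2\pi i/N}$ then has degree $\varphi(12M)/4=M$ over $\mathbb Q(\zeta)$.

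Condition (C4) holds for any roots of unity $\gamma_j$. Indeed, the conjugates of a nonzero $k\in\Gamma$ have modulus at most $q\|k\|$, and their product has modulus at least 1.

### C. Perturbations with new orientations

The pattern scatters a critical wave $p\notin P$ into other critical waves. The number of available scattering vectors grows like $M^2$, while the damping $m$ stays fixed. We therefore need a bound that is independent of $M$.

Call $s\ne0$ a *partner* of $p$ if $s\in P+P$ and $p'=s-p\in\Sigma$. Note that $P\subset P+P$.

**Lemma 2.** *For every $p\in\Sigma\setminus P$, the sum of $|\hat V(s)|$ over the partners of $p$ is at most 54. Hence (C3) holds.*

*Proof.* Take $n$ divisible by 24, so that $q\in\mathbb K$. Each partner satisfies
$$p\bar s+\bar ps=|p|^2+|s|^2-|p'|^2\in\mathbb K .$$
Two nonparallel partners therefore force $p\in\mathbb K$. So if $p\notin\mathbb K$, all the points $p-s$ lie on one line through $p$. This line meets $\Sigma$ in at most three other points, and (4) gives the bound $3\cdot18$.

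If $p\in\mathcal O$, then $p$ belongs to a copy absent from $P$, by (3). Lemma 1 shows that it has no partners.

It remains to treat $p\in\mathbb K\setminus\mathcal O$. We show that $p$ has at most nine partners, each with $\hat V(s)=6$. Choose a prime $\mathfrak p$ whose valuation $v$ has $v(p)<0$, and let $s=k+k'$ be a partner. Then $v(p')=v(p)$. Since $p\bar p$ and $p'\bar p'$ are units, $v(\bar s)>0$. We will also use the fact that an embedding maps $\mathbb K\cap\Sigma$ into two circles with radius ratio $q$, and that its action on $\sqrt3$ decides which circle is the larger.

*Step 1: $|k|\neq|k'|$.* Otherwise $s=k(1-\omega)$ with $\omega$ a root of unity. As $s$ is not a unit, $\omega$ has prime power order, and $v(s)=v(\bar s)>0$. Consider the identity
$$pp'\bar s-|p|^2s=(|p'|^2-|p|^2)\,p .$$
Its left side has valuation $v(s)+2v(p)$. Hence $|p|\ne|p'|$ and
$$v(s)=v(q^2-1)-v(p)>\tfrac12v(2),$$
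where we used $(q^2-1)^2=2q^2$. So either $\omega=-1$ or $\omega$ has odd order.

In both cases $\sqrt3\notin\mathbb Q(\omega)$. We can thus choose $\sigma$ with $|1-\sigma\omega|\ge\sqrt3$ and with $\sigma k$ on the larger circle, of radius $R$. Then
$$|\sigma s|\ge\sqrt3R>(1+1/q)R=|\sigma p|+|\sigma p'|,$$
which is impossible.

By the tables, either $k$ and $k'$ lie in different copies, or $|s|^2\in\{4+\sqrt3,\,5+2\sqrt3\}$. In both cases $\hat V(s)=6$.

*Step 2: $|p|\ne|p'|$.* Otherwise choose $\sigma$ so that $\sigma p$ and $\sigma p'$ lie on the smaller circle, of radius $R'$. Then $|\sigma s|\le2R'$. If $k,k'$ lie in one copy, $|\sigma s|^2/R'^2$ again belongs to $\{4+\sqrt3,\,5+2\sqrt3\}$, a contradiction.

If they lie in different copies, then $k'/k=(1+\zeta)^{\pm1}\omega$ with $\omega\notin\mathbb U_{12}$. The order of $\omega$ is divisible by 8, by 9, or by a prime $\ell\ge5$. Its conjugates over $\mathbb Q(\zeta)$ accordingly include a coset of $\mathbb U_2$, a coset of $\mathbb U_3$, or all but at most one point of a coset of $\mathbb U_\ell$. Each such set meets every closed half-plane bounded by a line through 0. We may therefore change $\sigma$, without changing it on $\mathbb Q(\zeta)$, so that $\sigma k$ and $\sigma k'$ form an angle of at most 90°. Then $|\sigma s|^2\ge(1+q^2)R'^2>4R'^2$, again a contradiction.

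*Step 3: the partners satisfy a congruence.* Label $k,k'$ so that $|k|=|p|$. The triangles $s=k+k'$ and $s=p+p'$ are congruent and distinct, so $p$ is the mirror image of $k$ in the line through $s$. Write $k'/k=Q\beta$, where $\beta$ is a root of unity and $Q=q^{\pm1}$ is fixed by $|p|$. Then
$$p=k\,\frac{1+Q\beta}{1+Q\bar\beta}. \tag{6}$$
Given $p$, the value of $\beta$ determines $k$ and hence $s$.

A prime dividing both $1+Q\beta$ and $1+Q\bar\beta$ divides $Q^2-1$, so it lies over 2. If a prime over 2 divides either number, then $\beta^2\equiv1$ modulo that prime, so the order of $\beta$ is a power of 2. Both numbers then lie in a field $\mathbb Q(\mathbb U_{3\cdot2^j})$. This field has only one prime over 2, so the two conjugate numbers have equal valuations there.

Since $v(p)<0$, it follows that $\mathfrak p$ lies over an odd prime $\ell$. Every partner has $\beta\equiv-Q\pmod{\mathfrak p}$. The quotient of any two values of $\beta$ therefore has order a power of $\ell$.

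*Step 4: there are at most nine values of $\beta$.* Otherwise some quotient $\omega=\beta/\beta'$ has order $\ell^j\ge11$. We may assume that $\ell^j$ divides the order of $\beta$.

By Step 3, $x=1+Q\bar\beta$ is coprime to $\bar x$, so $x$ is exactly the denominator of $p$. Equation (6) for $\beta'$ shows that $x$ divides $1+Q\bar\beta'$, and hence divides $1-\omega$. By conjugation $\bar x$ also divides $1-\omega$, and therefore so does $x\bar x$. Let $\mathcal N(x)$ be the geometric mean of $|\sigma x|$ over all embeddings. We obtain
$$\mathcal N(x)^2\le\mathcal N(1-\omega)=\ell^{1/\varphi(\ell^j)}\le11^{1/10}<1.3. \tag{7}$$

On the other hand, $|\sigma Q|$ equals $q$ for half of the embeddings and $1/q$ for the rest. Thus $\mathcal N(x)$ is $q^{1/2}$ times the geometric mean of $|1+y_\sigma|$, where $y_\sigma=\operatorname{sign}(\sigma Q)\,\sigma\beta/q$.

Group together the embeddings that agree on $\mathbb U_{24}$ and on the roots of unity of order prime to $\ell$. If $\ell^2$ divides the order of $\beta$, then in each group $y_\sigma$ runs uniformly over a union of cosets of $\mathbb U_\ell$. Otherwise $\ell\ge11$, and $y_\sigma$ runs uniformly over one coset with a point deleted.

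The product of $|1+y|$ over a full coset is $|1+y^\ell|\ge1-q^{-3}>0.86$. A deleted factor is at most $1+1/q<1.52$. The geometric mean is therefore at least
$$\min\{0.86^{1/3},\ (0.86/1.52)^{1/10}\}>0.9 .$$
This gives $\mathcal N(x)^2>0.81\,q>1.5$, contradicting (7). ∎

Conditions (C1)–(C4) are now established in case (a).

### D. Arbitrary orientations

For $s\in P$, the proof of Lemma 2 used only $|\hat V(s)|\le18$. With these weights replaced by 18, its conclusion does not involve $\alpha$.

This conclusion and property (R) are first-order statements about the real and imaginary parts of the $\gamma_j$. By the Tarski–Seidenberg theorem [16], the set of orientations at which either fails is semialgebraic. That set misses the dense set of tuples treated above. It therefore has empty interior in the $M$-torus, and a semialgebraic set with empty interior has measure zero. Outside it, (C1), (C3) and (5) hold by the same calculations.

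Next let $(z_1,\dots,z_M)\ne0$ be an element of $\mathbb Z[\zeta]^M\cong\mathbb Z^{4M}$, with total word length $h$ in the generators $S$. Taking norms shows that some $|z_j|\ge1/(qh)$. Varying that $\gamma_j$, we see that the orientations with $|\sum z_j\gamma_j|<h^{-\tau}$ have measure $O(h^{1-\tau})$. For $\tau=4M+2$ these measures are summable over $\mathbb Z^{4M}$. Each exact relation $\sum z_j\gamma_j=0$ holds only on a null set.

By the Borel–Cantelli lemma, almost every tuple is independent over $\mathbb Q(\zeta)$ and satisfies (C4). Then (5) gives (C2), which settles the four conditions in case (b).

### E. Phase locking for every $M$

In case (c), $P=\mathbb U_NS$ and $\Gamma=\mathbb Z[\mathbb U_N]$. If $M$ has a prime factor $\ell\ge5$, the kernel in (5) is too large, because 3- and 4-wave resonances do not detect regular $\ell$-gons of wavevectors. The term $\eta u^{N-1}$ locks the extra phases.

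Take $a_k$ constant on each circle. By (3) and rotational symmetry, (C1) reduces to two equations. At $\eta=0$ their Jacobian is the restriction of $H_P$ to vectors constant on each circle, which is positive definite. The implicit function theorem gives a solution $a_k=1+O(\eta)$. The finitely many coefficients of $V$ change by $O(\eta)$, so (C3) persists. Condition (C4) is unchanged.

To verify (C2), split vectors into even and odd parts under $k\to-k$. On even vectors, $H_P$ is positive definite at $\eta=0$ and hence for small $\eta$.

For real odd $g$, replace $a_k$ by $a_ke^{i\theta g(k)}$ and differentiate the spatial mean of $\int_0^uf$ twice at $\theta=0$. By (C1), the result is
$$\langle ag,H_P\,ag\rangle=\frac\alpha3I_3-\frac14I_4+\frac\eta NI_N,\qquad I_j=\sum_{k_1+\dots+k_j=0}a_{k_1}\cdots a_{k_j}\Big(\sum_ig(k_i)\Big)^2 .$$
By (R), the form $\alpha I_3/3-I_4/4$ depends on $g$ only modulo the space in (5). It is positive definite on the quotient at $\eta=0$, and hence for small $\eta$. Since $I_N\ge0$, we have $H_P\ge0$. A null vector must be additive on each copy and must satisfy $I_N=0$.

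A regular $\ell$-gon in $\mathbb U_N$, with $\ell\ge5$ prime, can be extended to a vanishing sum of $N$ terms by adding one triad and some opposite pairs. So $g$ sums to zero on it. For $\ell=2,3$ the same follows from additivity on each copy.

The Rédei–de Bruijn–Schoenberg theorem [17] states that these regular prime polygons generate all integer relations among the elements of $\mathbb U_N$. Thus $g|_{\mathbb U_N}$ extends additively to $\Gamma$. The triads $k+\zeta k=(1+\zeta)k$ show that the extension agrees with $g$ on all of $P$. Conversely, an additive $g$ annihilates every $I_j$. This proves (C2).

## V. Exact solutions and their stability

The following proposition completes the proof of the theorem.

**Proposition.** *Let $P$ be a finite union of copies of $S$, let $f$ be a real polynomial, and assume (C1)–(C4). For all large $c$, Eq. (1) has a stable analytic steady solution whose Fourier coefficients are within $O(c^{-1/2})$ of those of $u_0$ in $\ell^1(\Gamma)$. It shares the rotation and reflection symmetries of $u_0$ about the origin.*

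We use Newton's method with an approximate inverse, as in Zehnder [18]. The idea of factoring the linearized operator through its translation modes comes from KAM theory in configuration space [19]. All the estimates needed are given below. The constants $C$ and $\kappa$ are positive and independent of $c\ge1$.

### A. Norms and rescaling

For $0\le\rho\le1$ and $n\ge0$, set
$$\|y\|_{\rho,n}=\sum_{k\in\Gamma}(1+\|k\|)^ne^{\rho\|k\|}|\hat y(k)| .$$
We consider operators of the form
$$Ae^{i\xi\cdot x}=\sum_{k\in\Gamma}A_k(\xi)e^{i(\xi+k)\cdot x},\qquad \xi\in\mathbb R^2 .$$
Define $|A|_{\rho,n}$ by the same weighted sum, with $\sup|A_k|$ in place of $|\hat y(k)|$. Define $\|A\|_{\rho,n}$ by using instead
$$[A_k]=\sum_{|\mu|\le2}\frac{c^{-|\mu|/2}}{\mu!}\sup|\partial_\xi^\mu A_k| .$$
We omit $n$ when it is zero. These norms are submultiplicative, and the operator norms are unchanged by taking adjoints. Moreover $|A|_{\rho}$ bounds the action of $A$ both in the norm $\|\cdot\|_\rho$ and on $L^2(\mathbb R^2)$.

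Let $L(\xi)=(|\xi|^2-1)^2(|\xi|^2-q^2)^2$, and let $T$ be the Fourier multiplier $(1+cL)^{-1/2}$. It equals 1 on $\Sigma$ and is $O(c^{-1/2})$ outside any fixed neighborhood of $\Sigma$. Differentiation gives $|\partial^\mu T|\le Cc^{|\mu|/2}T$ for $|\mu|\le2$.

With $u=Ty$, the steady equation and its derivative become
$$\mathcal F(y)=(1-T^2)y+Tf(Ty)=0,\qquad \mathcal A(y)=1-T^2+Tf'(Ty)T .$$
Since $Tu_0=u_0$, condition (C1) gives
$$\|\mathcal F(u_0)\|_1\le Cc^{-1/2}. \tag{8}$$

For a basis $g_1,\dots,g_d$ of the real additive maps on $\Gamma$, define $D_je^{ik\cdot x}=g_j(k)e^{ik\cdot x}$. Choose the basis so that the odd functions $z_j=D_ju_0$ have orthonormal coefficient vectors. Each $D_j$ obeys the product rule and commutes with $T$, so
$$\mathcal A(y)D_jy=D_j\mathcal F(y). \tag{9}$$

### B. Sideband perturbations

Let $E$ consist of $P$ and all $p\in\Sigma$ such that $\hat V(p-p')\ne0$ for some other $p'\in\Sigma$. This set is finite, because $\Sigma\cap(\Sigma-s)$ is finite for $s\ne0$.

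By (C1), the matrix $H_E=(\hat V(p-p'))_{p,p'\in E}$ splits into $H_P$ and a second block. That block is positive definite by (C3). Let $\pi$ be the orthogonal projection onto $\ker H_E$. By (C2), this kernel is spanned by the coefficient vectors of the $z_j$.

Fix a small $r_0$ such that the discs of radius $r_0$ about the points of $E$ are disjoint. Let $0\le\chi\le1$ be smooth and even, supported in $|\delta|<r_0$, and equal to 1 near 0. For $s\neq0$, the symbol of $\mathcal A(u_0)$ is $\hat V(s)T(\xi)T(\xi+s)$. Define $K_0$ by multiplying it by
$$\sum_{p:\ p,\,p+s\in E}\chi(\xi-p),$$
and leaving the symbol with $s=0$ unchanged. Wherever this alters a symbol, $\xi$ or $\xi+s$ is a fixed distance from $\Sigma$. Hence
$$\|\mathcal A(u_0)-K_0\|_{1,\tau}\le Cc^{-1/2}. \tag{10}$$

For $|\delta|<r_0$, the operator $K_0$ acts on the frequencies $E+\delta$ by the matrix
$$K_\delta=1-T_\delta^2+T_\delta\big[\chi(\delta)H_E+(1-\chi(\delta))m\big]T_\delta,\qquad T_\delta=\operatorname{diag}T(p+\delta).$$
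At all other frequencies it is a scalar not less than $\min(1,m)$. In particular $K_0z_j=0$.

Put $\lambda(\delta)=\min(1,\sqrt c\,|\delta|)$. We claim that
$$K_\delta\ge\kappa\big[(1-\pi)+\lambda(\delta)^2\pi\big]. \tag{11}$$
The bracket in the definition of $K_\delta$ is at least $\kappa(1-\pi)$, and $(1-T_\delta)^2\le1-T_\delta^2$. So $\langle\phi,K_\delta\phi\rangle$ controls $|(1-\pi)\phi|^2$. It also controls $|(1-T_\delta^2)^{1/2}\phi|^2$, and therefore $|(1-T_\delta^2)^{1/2}\pi\phi|^2$.

For each $\delta\neq0$, all $k\in P$ except those on at most one line through 0 satisfy $|k\cdot\delta|\ge\kappa|\delta|$. For these $k$ and small $r_0$, we have $1-T(k+\delta)^2\ge\kappa\lambda(\delta)^2$. Each exceptional $k$ is the sum of the nonexceptional vectors $e^{\pm i\pi/3}k\in P$. Since $\pi\phi=(a_kg(k))$ with $g$ additive, the nonexceptional components control all of $\pi\phi$. This proves (11).

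Now assume $c^{-1/2}<r_0$. Let $Z(h_1,\dots,h_d)=\sum z_jh_j$, and let $J$ be the Fourier projection onto $|\delta|<c^{-1/2}$. We regard $\lambda$ and $\chi$ as Fourier multipliers. Since $JZ^*ZJ=J$, the operator $\Pi=ZJZ^*$ is an orthogonal projection. Define
$$\Lambda=1-\Pi+Z\lambda JZ^*,\qquad \Lambda^{-1}=1-\Pi+Z\lambda^{-1}JZ^*,$$
with $\lambda^{-1}$ set to zero at $\delta=0$. Then $\Lambda\Lambda^{-1}=1-\pi_0$, where $\pi_0$ acts as $\pi$ in the single block $\delta=0$ and vanishes elsewhere. On $L^2(\mathbb R^2)$, $\pi_0=0$ and $\Lambda$ is injective.

Put $B_0=\Lambda^{-1}K_0\Lambda^{-1}+\pi_0$. The blocks have a fixed finite size, so (11) gives
$$K_0=\Lambda B_0\Lambda,\qquad B_0\ge\kappa,\qquad |B_0^{-1}|_1\le C. \tag{12}$$
The small divisors are confined to $\Lambda^{-1}$. By (C4),
$$\|\Lambda^{-1}y\|_{\rho-\theta}\le C\theta^{-\tau}\|y\|_\rho\qquad(0<\theta\le\rho). \tag{13}$$

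### C. Factorization of the linearized operator

Let $y$ be real and even, with $\|y-u_0\|_{\rho,\tau+1}\le\nu$ for a small constant $\nu$. Write $e=\mathcal F(y)$ and
$$W=1+\sum_j(D_jy-z_j)\,\chi\,\bar z_j .$$
Applying the multiplier $\chi$ to $\bar z_iz_j$ gives $\delta_{ij}$, so $Wz_j=D_jy$. Also $\|W-1\|_{\rho,\tau}\le C\nu$, so $W$ is invertible. It commutes with the reflection $x\to-x$.

**Lemma 3.** *There are operators $B$ and $R$ such that*
$$W^*\mathcal A(y)W=\Lambda(B_0+B)\Lambda+R,$$
*with $\pi_0B=0$, $\ |B|_\rho\le C(\nu+c^{-1/2})$, and $|R|_{\rho'}\le C\|e\|_{\rho',1}$ for all $\rho'\le\rho$.*

*Proof.* Let $X=W^*\mathcal A(y)W-K_0$. This operator is self-adjoint and commutes with $x\to-x$. By (9) and (10),
$$Xz_j=W^*D_je,\qquad \|X\|_{\rho,\tau}\le C(\nu+c^{-1/2}).$$
Split $X$ into four blocks using $\Pi$ and $1-\Pi$. The block $(1-\Pi)X(1-\Pi)$ is unchanged by multiplication by $\Lambda$ on either side, so we assign it to $B$.

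The block $(1-\Pi)X\Pi$ equals $(1-\Pi)(XZ)JZ^*$. Let $U_k(\delta)$ be the symbols of $XZ$. The values $U_k(0)$ are the Fourier coefficients of the functions $Xz_j$, and we assign their contribution to $R$. The remainder satisfies
$$|U_k(\delta)-U_k(0)|\le C[U_k]\,\lambda(\delta).$$
Since $\lambda JZ^*=JZ^*\Lambda$, it has the required factor $\Lambda$ on the right. The adjoint block is treated by taking adjoints.

The last block is $ZJ(Z^*XZ)JZ^*$. Let $Y_k(\delta)$ be the symbols of $Z^*XZ$. The values $Y_k(0)$ are the Fourier coefficients of the functions $\bar z_iXz_j$, and self-adjointness gives $Y_k(-k)=Y_{-k}(0)^*$. Both families therefore satisfy the bound required of $R$.

For $k\ne0$, subtract from $Y_k(\delta)$ its value at whichever of $0$ and $-k$ is nearer to $\delta$, and assign the subtracted part to $R$. The remainder is at most
$$C[Y_k]\min\{\lambda(\delta),\lambda(\delta+k)\}\le C[Y_k]\frac{\lambda(\delta)\lambda(\delta+k)}{\lambda(k/2)}\le C\|k\|^\tau[Y_k]\,\lambda(\delta)\lambda(\delta+k).$$
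Here we used $\max(|\delta|,|\delta+k|)\ge|k|/2$ and (C4).

For $k=0$, assign $Y_0(0)$ to $R$. Reflection symmetry makes $Y_0$ even in $\delta$, so $|Y_0(\delta)-Y_0(0)|\le C[Y_0]\lambda(\delta)^2$.

The remainder of the last block thus has a factor $\Lambda$ on each side. Summing over $k$ gives $|B|_\rho\le C\|X\|_{\rho,\tau}$. Finally, replacing $B$ by $(1-\pi_0)B$ does not change $\Lambda B\Lambda$. ∎

### D. Newton iteration and stability

Fix $\nu$ small and take $c$ large. By (12) and a Neumann series, $|(B_0+B)^{-1}|_\rho\le C$. Set
$$\phi=\Lambda^{-1}(B_0+B)^{-1}\Lambda^{-1}W^*e,\qquad h=W\phi .$$
The function $W^*e$ is even and the $z_j$ are odd, so $\pi_0W^*e=0$. We also have $\pi_0(B_0+B)=\pi_0$. Hence $\Lambda(B_0+B)\Lambda\phi=W^*e$, and Lemma 3 gives
$$\mathcal A(y)h=e+(W^*)^{-1}R\phi .$$
Using (13) twice, together with the quadratic Taylor remainder of $\mathcal F$, we obtain
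$$\|h\|_{\rho-\theta,\tau+1}\le C\theta^{-3\tau-1}\|e\|_\rho,\qquad \|\mathcal F(y-h)\|_{\rho-\theta}\le C\theta^{-4\tau}\|e\|_\rho^2 . \tag{14}$$

If $y$ has the symmetries of $u_0$, we replace $h$ by the real part of its average over those symmetries. This operation commutes with $\mathcal A(y)$, fixes $e$, and increases none of the norms. So (14) still holds.

Start from $y_0=u_0$ and $\rho_0=1$. Put $y_{j+1}=y_j-h_j$ and $\rho_{j+1}=\rho_j-2^{-j-2}$. By (14), for a suitable constant $C_1$, the numbers
$$x_j=C_1\,16^{\tau(j+1)}\|\mathcal F(y_j)\|_{\rho_j}$$
satisfy $x_{j+1}\le x_j^2$, and $\|h_j\|_{\rho_{j+1},\tau+1}\le Cx_j$. By (8), $x_0=O(c^{-1/2})$. For large $c$ the corrections therefore sum to $O(c^{-1/2})<\nu$, which justifies every step.

The iterates converge in $\|\cdot\|_{1/2,\tau+1}$ to a zero $y$ of $\mathcal F$. Since $|k|\le q\|k\|$, the function $u=Ty$ is real analytic. It is a steady solution with the stated symmetry and error bound.

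At this solution $e=0$, so $R=0$ in Lemma 3. We may also assume $|B|_0\le\kappa/2$. For nonzero $w\in H^4(\mathbb R^2)$, put $\phi=W^{-1}T^{-1}w\in L^2(\mathbb R^2)$. As $\mathcal A(y)=T\mathcal HT$,
$$\langle w,\mathcal Hw\rangle=\langle\Lambda\phi,(B_0+B)\Lambda\phi\rangle\ge\frac\kappa2\|\Lambda\phi\|_{L^2}^2>0 .$$
This proves the proposition and the theorem. ∎

## VI. Conclusions

The main results are the following.

- The unmodified Lifshitz–Petrich equation, at one fixed wavenumber ratio, has exact stable quasipatterns of every order $12\cdot2^i3^j$. In the sense of linear stability, this answers the question of higher-order patterns raised in [8], with no additional length scale.
- Any number of 12-fold patterns can be stably superposed at almost any relative angles. The angular power distribution can therefore approximate any distribution of period 30°, including the uniform one. Nearly uniform rings in a spectrum do not by themselves imply time dependence.
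- With an arbitrarily weak extra term, every order $12M$ occurs. Taking $M=n$ gives a stable quasipattern invariant under rotation by $\pi/n$, for any $n$, without the retuning of wavenumbers proposed in [2]. Its full rotational order is a multiple of 12.

These statements concern linear stability in the model (1). They are not claims of lowest energy: for large $M$ and $c\to\infty$, the energy density of an MDS is about $-\varepsilon^2/12$, against $-\varepsilon^2/6$ for stripes. The threshold for $c$ is not shown to be uniform in $M$. Nonlinear stability, and the existence of such states in a forced fluid layer, are not established here.
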